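\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Halt}{\mathsf{Halt}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Same}{\mathsf{Same}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Cert}{\mathsf{Cert}}

\title{The Query Complexity of Testing Linear-Invariant Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

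\begin{document}
\maketitle

\begin{abstract}
Bhattacharyya, Grigorescu and Shapira (FOCS 2010) proved that a property of Boolean functions on $\F_2^n$ is testable with one-sided error if it is defined by forbidding induced solutions to linear systems of complexity $1$. Tidor and Zhao later removed the restriction on the complexity. We ask how many queries such tests really need when only finitely many systems are forbidden, and prove the following.
\begin{enumerate}
\item For every finite family of complexity $1$, the number of queries is at most a tower of twos of height $O(1/\eps)$.
\item This is optimal. One fixed finite family of complexity $1$ requires a tower of height $\Omega(1/\eps)$, even for adaptive testers with two-sided error.
\item The restriction on the complexity cannot be dropped from the first result. For every $k$, some finite family requires a number of queries at the $k$th level of the Ackermann hierarchy.
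\end{enumerate}
In particular, no primitive recursive function bounds the query complexity of all finite families. To our knowledge, no super-polynomial lower bound was known for any of them.
\end{abstract}

\section{Introduction}\label{sec:intro}

It is now known which linear-invariant properties of Boolean functions can be tested with one-sided error and a constant number of queries. Much less is known about the constant. The general proofs rely on regularity lemmas, and they give either enormous bounds or none at all. One might hope that this is a defect of the proofs, at least for properties with a finite description. We show that it is not. For systems of complexity $1$ we determine the worst-case query complexity up to a constant factor in the height of a tower. For general systems we show that it climbs through the entire Ackermann hierarchy.

\subsection{Background on property testing}

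A function $f:\F_2^n\to\{0,1\}$ is \emph{$\eps$-far} from a property if it differs on at least $\eps2^n$ points from every function that has the property. A \emph{tester} is a randomized algorithm with oracle access to $f$. It must accept with probability at least $2/3$ if $f$ has the property, and reject with probability at least $2/3$ if $f$ is $\eps$-far from it. It has \emph{one-sided error} if it never rejects a function with the property. The subject goes back to the linearity test of Blum, Luby and Rubinfeld \cite{BLR}. Kaufman and Sudan \cite{KS} proposed invariance under linear maps of the domain as the common explanation for such tests.

\subsection{Forbidding induced linear systems}

We work in the framework of Bhattacharyya, Grigorescu and Shapira \cite{BGS}.

\begin{definition}[$\cF$-free]
A \emph{pattern} is a pair $(M,\sigma)$, where $M$ is a matrix over $\F_2$ with $k\ge3$ columns and $\sigma\in\{0,1\}^k$. An \emph{instance} of it in $f:V\to\{0,1\}$ is a tuple $x\in V^k$ with $Mx=0$ and $f(x_i)=\sigma_i$ for all $i$. A function is \emph{$\cF$-free} if it has no instance of any pattern in the family $\cF$.
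\end{definition}

Composing an $\cF$-free function with a linear map gives an $\cF$-free function. Let $q_\cF(\eps)$ be the least $q$ such that, for every $n$, $\cF$-freeness has a one-sided tester making $q$ queries. Define $q^\pm_\cF(\eps)\le q_\cF(\eps)$ in the same way, but allowing two-sided error. Testers may be adaptive.

\begin{definition}[Complexity \cite{GT10}]\label{def:cx}
Let $D\ge1$. The matrix $M$ has \emph{complexity at most $D$} if for every $i$ there are $a^0,\dots,a^D\in\ker M\subseteq\F_2^k$ such that $a^l_i=1$ for all $l$, and every $j\ne i$ has $a^l_j=0$ for some $l$.
\end{definition}

Equivalently, the variables other than $x_i$ can be split into $D+1$ classes, none of which determines $x_i$. A single equation in three or more variables has complexity $1$.

The main theorem of \cite{BGS}, in its full form, says that $q_\cF(\eps)$ is finite for every family of complexity $1$. Its proof iterates Green's regularity lemma \cite{Green}, so even for finite $\cF$ the bound is an iterated tower. The authors point out how poor this bound is, and ask which properties admit a polynomial one. Fox, Tidor and Zhao \cite{FTZ} extended the theorem to all finite fields, with a bound for finite families that they describe as being of tower type. Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL} treated affine-invariant families of bounded complexity. Tidor and Zhao \cite{TZ} then proved the conjecture of \cite{BGS} that $q_\cF(\eps)$ is finite for every family. These last two proofs give no explicit bound.

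The lower bounds we know of for finite families are only polynomial in $1/\eps$; see \cite{FK,FL}. For a single equation with $\sigma=1^k$, the truth is polynomial, by work of Fox, Lov\'asz and Sauermann \cite{FL,FLS}.

\subsection{The main result}

Let $\tow(0)=1$ and $\tow(h+1)=2^{\tow(h)}$, and round non-integer heights down.

\begin{theorem}[Main Result]\label{thm:main}
\leavevmode
\begin{enumerate}
\item There is an absolute constant $C$ such that every finite family $\cF$ of complexity $1$ satisfies $q_\cF(\eps)\le\tow(C/\eps)$ for all sufficiently small $\eps$.
\item There are a finite family $\cF$ of complexity $1$ and a constant $c>0$ such that $q^\pm_\cF(\eps)\ge\tow(c/\eps)$ for all sufficiently small $\eps$.
\end{enumerate}
\end{theorem}

The first part follows from an explicit bound that also covers infinite families (Theorem~\ref{thm:upper}). Both parts are proved by counting instances. They therefore also show that, for two colors over $\F_2$, the best general bound in the induced removal lemma of \cite{BGS,FTZ} is $\delta^{-1}=\tow(\Theta(1/\eps))$.

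\subsection{Systems of higher complexity}

In view of \cite{TZ}, one would like to extend the first part of Theorem~\ref{thm:main} to all finite families. Our second result shows that this is impossible. Write $g^{(j)}$ for the $j$-fold iterate of $g$, and put $\Ack_0(n)=n+1$ and $\Ack_{k+1}(n)=\Ack_k^{(n)}(n)$. Thus $\Ack_2$ is exponential, $\Ack_3$ is of tower type, and every primitive recursive function is eventually dominated by some $\Ack_k$.

\begin{theorem}\label{thm:ack}
For every $k\ge2$ there is a finite family $\cF$ of complexity at most $k+5$ such that $q^\pm_\cF(\eps)\ge\Ack_k(\lceil1/\eps\rceil)$ for all sufficiently small $\eps$.
\end{theorem}

\subsection{Paper overview}

Section~\ref{sec:upper} proves the upper bound. Its outline, including the Ramsey argument near the origin, is that of \cite{BGS}. In place of the strong regularity lemma we use an arithmetic version of the cylinder method of Conlon and Fox \cite{CF}, together with an entropy increment as in Fox \cite{Fox}.

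The lower bounds are our main contribution. Section~\ref{sec:rules} shows that forbidden patterns can simulate a finite set of inference rules. Section~\ref{sec:circuits} gives rules that run a chain of circuits, each of which builds the next. Section~\ref{sec:lower} chooses the circuits, and Section~\ref{sec:end} lists open problems.

Several ingredients of the lower bounds have precedents. Hyperplanes indexed by earlier coordinates appear in lower bounds for arithmetic regularity \cite{Green,HLMS}, which descend from Gowers \cite{Gowers}. Computations that build larger computations appear in the work of G\'acs \cite{Gacs}. We use low-degree extensions \cite{BFLS} and the self-correction of polynomials \cite{BLR,AKKLR}. The recursion behind Theorem~\ref{thm:ack} imitates the regularization of polynomial factors \cite{GT09}. Propagation of forced values also occurs in the recent disproofs of polynomial removal for ordered matrices \cite{OAI,Wang}.

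\section{Pseudorandom Sections of the Hypercube}\label{sec:upper}

Fix $f:V\to\{0,1\}$, where $V=\F_2^n$, and let $\rho(C)$ be the mean of $f$ on $C$. We say that $f$ is \emph{$\gamma$-uniform} on $x+H$ if $|\E_{y\in H}f(x+y)\chi(y)|\le\gamma$ for every nontrivial character $\chi$ of $H$. We quote two facts from \cite{BGS}.

\begin{lemma}\label{lem:restrict}
Let $f$ be $\gamma$-uniform on a coset $C$, and let $C'\subseteq C$ be a coset of codimension at most $t$ in $C$. Then $f$ is $2^t\gamma$-uniform on $C'$, and $|\rho(C')-\rho(C)|\le2^t\gamma$.
\end{lemma}

\begin{lemma}[Ramsey theorem for subspaces]\label{lem:ramsey}
For every $K$ there is a least $r=\Ram(K)$ such that every $2$-coloring of $\F_2^r\setminus\{0\}$ is constant on the nonzero points of some $K$-dimensional subspace.
\end{lemma}

We also need the standard counting lemma with explicit constants.

\begin{lemma}[Counting Lemma]\label{lem:count}
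Let $(M,\sigma)$ have complexity $1$ and $k\le K$ variables. Let $C_1,\dots,C_k$ be cosets of $H$ whose product contains a solution of $Mx=0$. Suppose that, for each $i$, $f$ is $\gamma$-uniform on $C_i$ and equals $\sigma_i$ on at least a $\theta$-fraction of it. Then at least a $(\theta^K-K\gamma)$-fraction of the solutions in $C_1\times\dots\times C_k$ are instances.
\end{lemma}

\begin{proof}
Let $g_i$ be the indicator of $f=\sigma_i$ on $C_i$. In $\E\prod_ig_i(x_i)$, replace the $g_i$ by their means one at a time. To bound the $i$th error, take $a^0,a^1$ from Definition~\ref{def:cx} and substitute $x+a^0y+a^1z$ for $x$, with $y,z$ uniform in $H$. For fixed $x$, the error has the form $\E_{y,z}(g_i-\E g_i)(x_i+y+z)B(y)B'(z)$ with $|B|,|B'|\le1$. By Fourier expansion and Cauchy--Schwarz, its absolute value is at most $\gamma$.
\end{proof}

The next lemma selects cosets that are all uniform and are arranged linearly. It is cheap because the subspace may depend on the selection.

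\begin{lemma}\label{lem:section}
Let $H\le V$, let $U$ have dimension $k\ge1$, and let $\phi_0:U\to V$ be linear. Let $\phi$ be uniform among the linear maps $U\to V$ that agree with $\phi_0$ modulo $H$. Put $t=\lceil2^{k+2}/\gamma^2\rceil$. There are subspaces $H^*\le H_\phi\le H$, of codimension at most $2^{kt}$ and $t$ in $H$ respectively, with $H^*$ independent of $\phi$, such that:
\begin{enumerate}
\item With probability at least $3/4$, $f$ is $\gamma$-uniform on $\phi(u)+H_\phi$ for all $u\ne0$.
\item For each $u\ne0$, choosing $\phi$ and then a uniform point of $\phi(u)+H_\phi$ gives a uniform point of $\phi_0(u)+H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We reveal $\phi$ gradually, starting from $H_0=H$. Suppose that $\phi$ is known modulo $H_j$. If $j=t$, or if $f$ is $\gamma$-uniform on $\phi(u)+H_j$ for all $u\neq0$, stop and put $H_\phi=H_j$. Otherwise take the first offending $u$ and character $\chi$, put $H_{j+1}=\ker\chi$, and reveal $\phi$ modulo $H_{j+1}$.

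At every moment, $\phi(u)$ is conditionally uniform in its coset for each $u\ne0$. This gives the second item. Each step has $2^k$ outcomes, so the decision tree has at most $2^{kt}$ internal nodes. Each node contributes one character, and we let $H^*$ be the intersection of all subspaces that occur.

The sum $\sum_{u\ne0}\rho(\phi(u)+H_j)^2$ lies in $[0,2^k]$. In each step, no term decreases in expectation, and the offending term gains at least $\gamma^2$. The expected number of steps is thus at most $2^k/\gamma^2$, so $t$ steps occur with probability at most $1/4$.
\end{proof}

As in \cite{BGS}, say that $\mu:\F_2^k\to\{0,1,*\}$ \emph{partially induces} $(M,\sigma)$ if some solution of $Mu=0$ has $\mu(u_i)\in\{\sigma_i,*\}$ for all $i$. Let $\Psi(k)$ be the least $K\ge3$ such that every $\mu$ that partially induces a member of $\cF$ partially induces one with at most $K$ variables. Pulling $\mu$ back along a projection shows that $\Psi$ is nondecreasing. Write $\exp_j$ for the $j$-fold iterate of $x\mapsto2^x$, and put
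\[
\Phi(k)=\exp_4\bigl(k+\Ram(\Psi(k))\bigr).
\]

\begin{theorem}\label{thm:upper}
There is an absolute constant $k_0$ such that every family $\cF$ of complexity $1$, finite or infinite, satisfies
\[
q_\cF(\eps)\le\Phi^{(\lfloor30/\eps\rfloor)}(k_1),\qquad\text{where }k_1=\max(k_0,\lceil4/\eps\rceil).
\]
\end{theorem}

If $\cF$ is finite, then $\Psi$ is bounded and $\Phi(k)\le\exp_5(k)$ for large $k$. The first part of Theorem~\ref{thm:main} follows.

\begin{proof}
If $n<k_1$, the tester reads all of $f$. So let $n\ge k_1$, and let $f$ be $\eps$-far from $\cF$-free.

\emph{The partition.} Let $h$ be the binary entropy function, with natural logarithms, and put $\Ent(H)=\E_x\,h(\rho(x+H))\in[0,\ln2]$. Start with any $H$ of codimension $k_1$. When $H$ has codimension $k$, set
\[
K=\Psi(k),\quad r=\Ram(K),\quad\theta=\frac\eps{16},\quad\gamma=\frac{\theta^K}{2K},\quad t=\Bigl\lceil\frac{2^{r+2}}{\gamma^2}\Bigr\rceil,\quad\gamma'=2^{-t}\gamma,\quad t'=\Bigl\lceil\frac{2^{k+2}}{\gamma'^2}\Bigr\rceil.
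\]
Apply Lemma~\ref{lem:section} with $U=V/H$, a linear section $\phi_0$, and the parameter $\gamma'$. Since $K,1/\eps\le k+r$, we have $t,t'\le\exp_2(O((k+r)^2))$. So $H^*$ has codimension at most $k+2^{kt'}\le\Phi(k)$, provided $k_0$ is large. If $\Ent(H)-\Ent(H^*)>\eps/40$, replace $H$ by $H^*$ and repeat. This happens at most $28/\eps$ times. Fix the final $H$.

For $u\ne0$ put $p_u=\rho(u+H)$ and $q_u=\rho(\phi(u)+H_\phi)$. The second item of Lemma~\ref{lem:section} and the concavity of $h$ give $\E q_u=p_u$ and $\E h(q_u)\ge\E_{x\in u+H}h(\rho(x+H^*))$. The relative entropy of two Bernoulli variables therefore satisfies $\E\,\KL(q_u\|p_u)=h(p_u)-\E h(q_u)$, and
\[
\E\Bigl[2^{-k}\sum_{u\ne0}\KL(q_u\|p_u)\Bigr]\le\Ent(H)-\Ent(H^*)\le\eps/40 .
\]
By Markov's inequality, we can fix $\phi$ such that the bracket is at most $\eps/20$ and $f$ is $\gamma'$-uniform on $\phi(u)+H_\phi$ for all $u\neq0$.

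Now apply Lemma~\ref{lem:section} to the subspace $H_\phi$, with $U=\F_2^r$, the zero map, and the parameter $\gamma$. We obtain a linear map $\psi:\F_2^r\to H_\phi$ and a subspace $H'$ of codimension at most $t$ in $H_\phi$, such that $f$ is $\gamma$-uniform on $\psi(w)+H'$ for all $w\ne0$. By Lemma~\ref{lem:ramsey}, there are a $K$-dimensional $U'\le\F_2^r$ and a value $\sigma_0$ that $f$ takes on at least half of $\psi(w)+H'$ for every nonzero $w\in U'$.

\emph{The modification.} Put $\mu(0)=\sigma_0$. For $u\ne0$, let $\mu(u)$ be $0$ if $q_u<2\theta$, be $1$ if $q_u>1-2\theta$, and be $*$ otherwise. Let $g$ equal $\mu(u)$ on $u+H$ when $\mu(u)\ne*$, and equal $f$ elsewhere.

If $q\le p/2$, then $\KL(q\|p)\ge q\ln(q/p)+p-q\ge p(1-\ln2)/2\ge p/7$. By this and the symmetric inequality, we change at most a $(4\theta+7\KL(q_u\|p_u))$-fraction of each nonzero coset. The total fraction changed is at most $2^{-k}+\eps/4+7\eps/20<\eps$. So $g$ is not $\cF$-free, and $\mu$ partially induces a member of $\cF$. Hence it partially induces some $(M,\sigma)\in\cF$ with at most $K$ variables, say at $(u_i)$.

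\emph{The count.} No coordinate vanishes on $\ker M$, and $\dim\ker M\le K$. So $Mw=0$ has a solution with all $w_i\in U'\setminus\{0\}$. Consider the cosets $\phi(u_i)+\psi(w_i)+H'$. On each of them, $f$ is $\gamma$-uniform and equals $\sigma_i$ with density at least $\theta$. For $u_i=0$ this holds by the choice of $U'$, and for $u_i\ne0$ by Lemma~\ref{lem:restrict}. By Lemma~\ref{lem:count}, the fraction of all solutions of $Mx=0$ that are instances in $f$ is at least
\[
\tfrac12\theta^K2^{-K(k+t'+t)}\ge1/\Phi(k).
\]

Let $L=\Phi^{(\lfloor28/\eps\rfloor+1)}(k_1)\ge\Phi(k)\ge2^K$. The tester queries the span of $\lfloor\log_2L\rfloor$ random vectors, and rejects if $f$ is not $\cF$-free there. It repeats this $2L$ times. Each round rejects with probability at least $1/L$, and the number of queries is at most $2L^2\le\Phi(L)$.
\end{proof}

\section{Forcing Values with Finitely Many Rules}\label{sec:rules}

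From now on we describe patterns by lists of linear forms, the rows of $M$ being the linear dependencies among the forms. Deleting forms does not increase the complexity.

\begin{lemma}\label{lem:cx}
\leavevmode
\begin{enumerate}
\item The forms $u+v$, where $uv$ ranges over the edges of a simple graph, have complexity $1$.
\item The forms $x+\sum_{j\in J}h_j$, for $J\subseteq[D+1]$, have complexity at most $D$.
\item If two systems of complexity at most $D$ are glued along one form $L$, and are otherwise independent, then the result has complexity at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the edge $uv$, use the two assignments that equal $1$ at $u$ only and at $v$ only. For the set $J$, use for each $j$ the assignment in which $h_j=1$, the other $h$'s vanish, and $x$ is chosen to make the form of $J$ equal $1$.

In the glued system, the vectors for $L$ are obtained by pairing up its vectors in the two systems. For any other form, take its vectors in its own system. One of them vanishes at $L$. Extend that one by zero, and the others arbitrarily.
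\end{proof}

\begin{definition}[Rule system]
A \emph{rule system} has finitely many \emph{names}, one of which is $\Halt$, and finitely many \emph{rules}
\[
P_1(L_1)\wedge\dots\wedge P_\ell(L_\ell)\Longrightarrow P_0(L_0).
\]
Here the $P_j$ are names and $L_0,\dots,L_\ell$ are distinct nonzero linear forms. The complexity of a rule is that of its forms. An \emph{interpretation} in $V$ assigns to every name $P$ a subset of $V$, also written $P$. It is \emph{closed} if the rules hold for all values of the variables in $V$.

A closed interpretation is \emph{$(\eta,\beta)$-hard} if $|\Halt|\le\beta|V|$, and every closed interpretation $(P')$ with $|P\setminus P'|\le\eta|V|$ for all $P$ has $\Halt'\ne\emptyset$.
\end{definition}

So in a hard interpretation $\Halt$ is tiny, but no small change can get rid of it.

\begin{proposition}\label{prop:reduce}
For every rule system of complexity at most $D$, there are a finite family $\cF$ of complexity at most $D$ and a constant $c_0>0$ with the following property. If the system has an $(\eta,\beta)$-hard interpretation with $\eta\le1$ and $\beta\le c_0\eta$, then $q^\pm_\cF(c_0\eta)\ge\log_2(1/\beta)-10$.
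\end{proposition}

To store all the sets in one Boolean function, we add boundedly many coordinates, which we call the \emph{type} of a point. The first lemma below distributes types among the names. The second lets a pattern recognize the type of a point. Both are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:types}
For every rule system there are a space $T_0=\F_2^r$ and a partition of $T_0\setminus\{0\}$ into nonempty classes $C_P$, one for each name, with the following property. For every rule and every $z\in C_{P_0}$, the variables can be given values in $T_0$ such that $L_0=z$ and $L_j\in C_{P_j}$ for all $j$.
\end{lemma}

When the vertices of a graph are labeled by vectors, the \emph{type} of an edge is the sum of the labels of its ends.

\begin{lemma}\label{lem:gadget}
For every $T_0\ne\{0\}$ there are a space $T\ge T_0$ and a function $\nu:(T\setminus T_0)\cup\{0\}\to\{0,1\}$ with the following property. For each nonzero $z\in T_0$ there is a simple graph, the \emph{$z$-gadget}, with two nonadjacent terminals and with edges colored $0$ and $1$, such that:
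\begin{enumerate}
\item In some labeling by $T$, the terminals sum to $z$, and every edge has a type $\tau\notin T_0$ with $\nu(\tau)$ equal to its color.
\item In any labeling in which every edge has a type $\tau$ that lies in $T_0\setminus\{0\}$ or has $\nu(\tau)$ equal to its color, the terminals sum to $z$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
To \emph{attach} a gadget to a form $L$, give its terminals the values $0$ and $L$, give its other vertices new variables, and add each edge as a form with the color of that edge.

For every rule and every choice of $z_j\in C_{P_j}$, $0\le j\le\ell$, put into $\cF$ the pattern in which $L_1,\dots,L_\ell$ have color $1$, $L_0$ has color $0$, and the $z_j$-gadget is attached to each $L_j$. For every $z\in C_{\Halt}$, also put in a single form of color $1$ with the $z$-gadget attached. By Lemma~\ref{lem:cx}, $\cF$ has complexity at most $D$. Let $E$ bound the number of edges of a gadget, and set $c_0=1/(4E|T|)$ and $\eps=c_0\eta$.

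Given a hard interpretation in $V$, define $f$ on $V'=V\times T$ as follows. If $\tau\in C_P$, then $f(x,\tau)=1$ exactly when $x\in P$. For all other $\tau$, $f(x,\tau)=\nu(\tau)$.

\emph{All instances meet a tiny set.} In any instance in $f$, a form carrying the $z$-gadget has type $z$. Since the interpretation is closed, the patterns coming from rules have no instances. So every instance contains a point of $N=\Halt\times C_{\Halt}$. This set has density at most $\beta$ and does not contain $0$.

\emph{$f$ is $2\eps$-far from $\cF$-free.} Suppose that an $\cF$-free $g$ differs from $f$ on at most $2\eps|V'|=\eta|V|/(2E)$ points. For any $x\in V$ and nonzero $z\in T_0$, the $z$-gadget on $(x,z)$ can be completed in $g$. Indeed, take the types from the first item of Lemma~\ref{lem:gadget}, translated so that the first terminal has type $0$, and choose the $V$-components of the non-terminal vertices at random. Each edge then has the wrong color with probability at most $\eta/(2E)$.

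Put $P'=\{x:g(x,z)=1\text{ for all }z\in C_P\}$, so that $|P\setminus P'|\le\eta|V|$. Suppose that the left side of a rule holds in $(P')$, and let $z\in C_{P_0}$. Give the variables types as in Lemma~\ref{lem:types}, and complete all the gadgets. Since $g$ is $\cF$-free, it must equal $1$ at the resulting value of $L_0$. Thus $(P')$ is closed, and so $\Halt'\ne\emptyset$. Completing one more gadget now gives an instance in $g$, a contradiction.

\emph{Testers.} Suppose that a tester makes $q\le\log_2(1/\beta)-10$ queries, and let $n$ be large. Choose independent uniformly random linear maps $A:\F_2^n\to V'$, $C:\F_2^n\to\F_2^{q+5}$ and $B:\F_2^{q+5}\to V'$.

With probability at least $31/32$, the image of $B$ misses $N$, and then $f\circ B\circ C$ is $\cF$-free. With probability at least $31/32$, $A$ is onto, and then $f\circ A$ is $\eps$-far from $\cF$-free. To see the latter, suppose that an $\cF$-free $g$ is at distance less than $\eps$ from $f\circ A$. Composing $g$ with a random linear right inverse of $A$ gives an $\cF$-free function whose expected distance from $f$ is less than $\eps+1/|V'|$. This is at most $2\eps$, because $\Halt\neq\emptyset$ implies $1/|V|\le\beta\le\eps$.

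Now reveal to the tester the value of $A$, or of $B\circ C$, at each query. At a query outside the span of the earlier ones, both values are uniform and independent of the past, as long as $C$ is injective on the span of the queries. That fails with probability at most $2^q/2^{q+5}$. So the acceptance probabilities on the two random inputs differ by at most $1/32$. But they must differ by at least $1/3-2/32$, a contradiction.
\end{proof}

The proof only uses points of nonzero type. The function $f$ therefore stays far from $\cF$-free if, as in \cite{FTZ}, instances through the origin are ignored.

\section{A Chain of Circuits}\label{sec:circuits}

We begin with an informal description. A sparse set can be changed at almost no cost, unless the rules force its points. We record many hyperplanes on a dense set, where most of them survive any small change, and let the rules intersect them. This forces subspaces of large codimension.

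There are only finitely many names, so the intermediate results have to be stored at different \emph{addresses}, and the rules have to be told how the addresses are wired together. The wiring is itself a union of a few affine subspaces. So a circuit whose wiring has been forced can force the wiring of a larger circuit. The last set forced in this way is $\Halt$.

Two details shape the definitions. Information moves between addresses by adding three points that are unconstrained in different coordinates, so we keep five copies of the address. Also, a circuit must compute in coordinates other than those of its own addresses, so we keep two banks of coordinates.

\subsection{Stages and gates}

Fix $d$, and take a rooted tree whose leaves all have depth $d$. The leaves are the \emph{stages} $1,\dots,s$. Each node $v$ has an $\F_2$-space $Y_v$, and its children are labeled by distinct elements of $Y_v$. At stage $i$ we have $Y_i=\F_2\times I_i$. The elements of $Y_i$ are the \emph{gates} of stage $i$, and we regard them as children of $i$, at depth $d+1$. The gates $(0,u)$ are the \emph{input gates}.

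Let $X=\bigoplus_vY_v$. For a node or gate $w$, let $\cell(w)$ be the set of $p\in X$ whose component at each proper ancestor of $w$ is the label of the next node on the path to $w$. Cells are affine subspaces, and cells of the same depth are disjoint. Let $\Delta_i$ be the sum of $\dim Y_v$ along the path from the root to $i$, including $i$.

Stage $i$ comes with positive integers $\kappa_i$, $m_i$ and $N_i<2^{m_i}$, a generator $\alpha$ of $\F_{2^{m_i}}^*$, and an injective affine map $\iota:\F_2^{\kappa_i}\times\F_{2^{m_i}}\to I_i$. Write $\inp(o,j)=(0,\iota(o,j))$ and $\ch(o,j)=(1,\iota(o,j))$. The \emph{wiring} $\Gamma_i\subseteq Y_i^3$ consists of the triples
\[
\bigl(\ch(o,1),\inp(o,1),\inp(o,1)\bigr)\quad\text{and}\quad\bigl(\ch(o,\alpha j),\ch(o,j),\inp(o,\alpha j)\bigr),
\]
which form two affine subspaces, together with some triples of input gates, called \emph{check triples}. The \emph{output gates} are the gates $\ch(o,\alpha^{N_i-1})$.

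We describe stage $i$ by subsets $S[i]\subseteq X^5$, one for each \emph{layout name} $S$ in the list below. Here $0\le l\le d$, and $c,e,e'\in[5]$ are distinct. A point $(p_1,\dots,p_5)$ belongs to
\begin{itemize}
\item $Z_{l,c}[i]$ if $p_c\in\cell(v)$ and the $Y_v$-component of $p_c$ is $0$, where $v$ is the node of depth $l$ on the path to $i$;
\item $\In_c[i]$ if $p_c$ lies in the cell of an input gate of stage $i$;
\item $\Gamma_{c,e,e'}[i]$ if $(p_c,p_e,p_{e'})\in\cell(a)\times\cell(a')\times\cell(a'')$ for some $(a,a',a'')\in\Gamma_i$;
\item $\Out[i]$ if $p_1$ and $p_2$ lie in the cell of the same output gate of stage $i$;
\item $\Halt[i]$ if $i=s$ and the point lies in $Z_{d,1}[s]$.
\end{itemize}

We make two assumptions. The first says that each stage is large enough to describe the next.
\begin{itemize}
\item[(A1)] Stage $1$ has no check triples. For $i<s$, the set $\Gamma_{i+1}$ is a union of at most $2^{\kappa_i}$ affine subspaces, and $3\Delta_{i+1}\le N_i$.
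\end{itemize}
Each $S[i+1]$ is then a union of at most $2^{\kappa_i}$ affine subspaces of codimension at most $N_i$. Padding with constant functions, we can write
\[
S[i+1]=\bigcup_{o\in\F_2^{\kappa_i}}\{t\in X^5:\varphi_{o,n}(t)=0\text{ for }0\le n<N_i\}
\]
with affine functions $\varphi_{o,n}:X^5\to\F_2$ that depend on $i$ and $S$. For $i=s$ we put $S[s+1]=\emptyset$ and $\varphi_{o,n}=1$.
\begin{itemize}
\item[(A2)] For each $i$ and $S$ we are given affine functions $\xi_u:X^5\to\F_2$, $u\in I_i$, with $\xi_{\iota(o,\alpha^n)}=\varphi_{o,n}$ for $n<N_i$. They satisfy $\xi_u=\xi_{u'}+\xi_{u''}$ for every check triple $((0,u),(0,u'),(0,u''))$.
\end{itemize}

For each $S$ and each gate $a$ we now define a set $R_a\subseteq X^5$, which is an affine subspace or empty. Let $R_{(0,u)}$ be the zero set of $\xi_u$. For $0\le n\le2^{m_i}-2$, let $R_{\ch(o,\alpha^n)}=\bigcap_{n'\le n}R_{\inp(o,\alpha^{n'})}$. For all remaining gates let $R_a=\emptyset$. Then
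\begin{equation}\label{eq:R}
R_{a'}\cap R_{a''}\subseteq R_a\ \text{ for }(a,a',a'')\in\Gamma_i,\qquad\qquad\bigcup_{a\text{ an output gate of }i}R_a=S[i+1].
\end{equation}

\subsection{The rules}

Let $V=X^5\times X^5$, and call the two factors \emph{banks}. Every name and rule below exists once for each bank. With a bank fixed, write $x_1,\dots,x_5\in X$ for the components of $x\in V$ in that bank, and $\bar x\in X^5$ for its part in the other bank. We say that $x$ has \emph{$c$-address} $a$ if $a$ is a gate and $x_c\in\cell(a)$.

For each layout name $S$ we use the following names, with these \emph{intended} interpretations.
\begin{itemize}
\item $S$ is the set of $x$ with $(x_1,\dots,x_5)\in\bigcup_iS[i]$.
\item $S^1$ and $S^2$ are affine subspaces of codimension at most $3\Delta_1$, or empty, whose union is the set of $x$ with $(x_1,\dots,x_5)\in S[1]$.
\item For $c\in[5]$, $G_{S,c}$ is the set of $x$ that have a $c$-address $a$ with $\bar x\in R_a$.
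\end{itemize}
The distinguished name is $\Halt$ of the first bank. Its density is at most $2^{-\dim Y_s}\le2^{-m_s}$.

We use the following abbreviations, in which the auxiliary variables are new at every occurrence. Let $\Same^0_c$ be the empty conjunction, and let
\begin{align*}
\Same_c^{l+1}(x,y)&=\Same_c^l(x,y)\wedge\Same_c^l(x,p)\wedge Z_{l,c}(p)\wedge Z_{l,c}(p+x+y),\qquad\Same_c=\Same_c^{d+1},\\
\Read_{S,c}(x)&=G_{S,c}(y)\wedge G_{S,c}(z)\wedge G_{S,c}(x+y+z)\wedge\Same_c(y,z)\wedge\Same_c(z,x+y+z).
\end{align*}
An \emph{$(S,c)$-certificate} for $x$ is one of the formulas
\[
\text{(i) }\ G_{S,c}(x),\qquad\qquad\text{(ii) }\ \Gamma_{c,e,e'}(x)\wedge\Read_{S,e}(x)\wedge\Read_{S,e'}(x).
\]
The rules are as follows. In (R2), the three certificates are arbitrary $(S,c)$-certificates. In (R3), $\bar S$ is the name $S$ of the other bank.
\begin{align*}
\text{(R1)}\quad&S^j(x)\wedge S^j(y)\wedge S^j(z)\Longrightarrow S(x+y+z)\qquad(j=1,2),\\
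\text{(R2)}\quad&\Cert(x)\wedge\Cert'(y)\wedge\Cert''(z)\wedge\Same_c(x,y)\wedge\Same_c(y,z)\Longrightarrow G_{S,c}(x+y+z),\\
\text{(R3)}\quad&\Read_{S,1}(x)\wedge\Read_{S,1}(y)\wedge\Out(y)\wedge\Read_{S,2}(z)\wedge\Same_1(x,y)\wedge\Same_2(y,z)\\
&\qquad\Longrightarrow\bar S(x+y+z).
\end{align*}
This rule system depends only on $d$.

\begin{lemma}\label{lem:closed}
The forms in each rule are distinct and have complexity $1$. The intended interpretation is closed.
\end{lemma}

\begin{proof}
View $x,y,z$ as consecutive edges of a path, so that $x+y+z$ is the edge joining its ends. A formula $\Read$ on an edge adds a new path of length three between the ends of that edge. A formula $\Same^{l+1}$ on edges $uv$ and $uv'$ adds a new vertex $w$, with $p=vw$ and $p+x+y=v'w$. Its recursive calls are again on edges with a common end. Every added edge has a new end, and no edge carries two names. So the forms are distinct edges of a simple graph, and Lemma~\ref{lem:cx} applies.

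We claim that if $\Same^l_c(x,y)$ holds, then each cell of depth $l$ contains both or neither of $x_c$ and $y_c$. This is trivial for $l=0$. For the inductive step, $Z_{l,c}(p)$ places $p_c$ in $\cell(v)$ for some $v$ of depth $l$. By induction, $x_c$ and $y_c$ lie in $\cell(v)$, and hence so does $(p+x+y)_c$. Both $p_c$ and $(p+x+y)_c$ have $Y_v$-component $0$. So $x_c$ and $y_c$ have the same $Y_v$-component, and the claim follows.

Cells and the sets $R_a$ are closed under sums of three points. By the claim, $\Read_{S,c}(x)$ therefore implies $x\in G_{S,c}$. By \eqref{eq:R}, so does every $(S,c)$-certificate, and (R2) holds. In (R3), one output gate $a$ is the $1$-address of $x$ and $y$ and the $2$-address of $y$ and $z$. So $\bar x,\bar y,\bar z$ and their sum lie in $R_a$, and \eqref{eq:R} gives the conclusion. Rule (R1) is clear.
\end{proof}

\subsection{Running the circuits}

Let $\eta<2^{-3\Delta_1}/3$, and let $(P')$ be a closed interpretation with $|P\setminus P'|\le\eta|V|$ for every name $P$. Call stage $i$ \emph{reached} if, in both banks and for all layout names $S$, the set $S'$ contains every $x$ with $(x_1,\dots,x_5)\in S[i]$.

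Now fix a bank and a layout name $S$. For a gate $a$ and $t\in X^5$, the pair $(a,t)$ is \emph{known} if, for every $c$, all $x$ with $c$-address $a$ and $\bar x=t$ lie in $G'_{S,c}$. The gate $a$ is \emph{complete} if $(a,t)$ is known for all $t\in R_a$. An input gate $a$ is \emph{intact} if, for every $c$, fewer than $1/6$ of the points with $c$-address $a$ lie in $G_{S,c}\setminus G'_{S,c}$.

\begin{lemma}\label{lem:run}
Stage $1$ is reached. If stage $i$ is reached, then:
\begin{enumerate}
\item Every intact input gate of stage $i$ is complete.
\item If $(a,a',a'')\in\Gamma_i$, and $(a',t)$ and $(a'',t)$ are known, then $(a,t)$ is known.
\item If $i<s$ and all input gates of stage $i$ are complete, in both banks and for all $S$, then stage $i+1$ is reached.
\end{enumerate}
\end{lemma}

\begin{proof}
If a subset of an affine subspace has relative density greater than $2/3$, then every point of the subspace is a sum of three points of the subset. (Choose two of the three at random.) Applying this to $S^1$ and $S^2$ and using (R1), we see that stage $1$ is reached.

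Suppose that stage $i$ is reached. Let $w$ be a node or gate of depth $l$ on the path to a gate of stage $i$. If $x_c,y_c\in\cell(w)$, then $\Same^l_c(x,y)$ can be satisfied in $(P')$. This follows by induction on $l$, taking $p_c$ in the cell of the parent $v$ of $w$, with $Y_v$-component $0$. Consequently, if $x\in G'_{S,c}$ has its $c$-address in stage $i$, then $\Read_{S,c}(x)$ can be satisfied with $y=z=x$.

For the first item, consider the points with $c$-address $a$ and $\bar x\in R_a$. If there are any, they form an affine subspace that contains at least half of the points with $c$-address $a$. More than $2/3$ of this subspace lies in $G'_{S,c}$. By (R2) with certificates of type (i), all of it does.

For the second item, let $x$ have $c$-address $a$ and $\bar x=t$. Let $c_1,\dots,c_4$ be the other four indices, and fix $p'\in\cell(a')$ and $p''\in\cell(a'')$. Obtain $x'$ from $x$ by replacing the components $c_1,c_2$ by $p',p''$. Obtain $x'''$ by replacing the components $c_3,c_4$ by $p',p''$, and obtain $x''$ by making both replacements. These three points have $c$-address $a$, have certificates of type (ii), and sum to $x$. Now apply (R2).

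For the third item, the second item and induction on $n$ show that the gates $\ch(o,\alpha^n)$ with $n<N_i$ are complete. Let $\bar x\in S[i+1]$. By \eqref{eq:R}, $\bar x\in R_a$ for some output gate $a$. Fix $p\in\cell(a)$. Obtain $x'$, $x''$ and $x'''$ from $x$ by replacing with $p$ its first component, its first two components, and its second component, respectively. These points sum to $x$, and (R3) puts $x$ in $\bar S'$.
\end{proof}

If stage $s$ is reached, then $\Halt'\ne\emptyset$. So, to prove that the intended interpretation is $(\eta,2^{-m_s})$-hard, it suffices to show that \emph{all input gates of a reached stage are complete}.

\section{Proofs of the Lower Bounds}\label{sec:lower}

\subsection{Complexity $1$}

Here each stage occupies a $\Theta(1/s)$-fraction of the space, and so most of its input gates are intact. We recover the others with an error-correcting code. Each stage is exponentially larger than the one before.

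\begin{proof}[Proof of the second part of Theorem~\ref{thm:main}]
Let $d=2$, let $b$ be large, and put $s=2^b+1$ and $\eta=2^{-b}/1000$. The root has the space $\F_2$ and two children. The first child has the zero space, and its only child is stage $1$. The second child has the space $\F_2^b$, and its children are the stages $2,\dots,s$. Set
\[
m_1=\lfloor b/10\rfloor,\qquad m_{i+1}=\lfloor2^{m_i/5}\rfloor,\qquad\kappa_i=m_i,\qquad N_i=2^{m_i}-1 .
\]
For $w=(o,\alpha^n)$ write $\varphi_w=\varphi_{o,n}$, and for $w=(o,0)$ put $\varphi_w=0$.

At stage $1$, let $\iota$ be the identity map and let $\xi_w=\varphi_w$. Then $\Delta_1=2m_1+2$, so $\eta<2^{-3\Delta_1}/3$. The points with a given $c$-address in stage $1$ have density $2^{-\Delta_1}>6\eta$. Hence all input gates of stage $1$ are intact, and therefore complete.

\emph{The code.} At a stage $i\ge2$, put $m=m_i$ and $k=2m$, and let $Q$ be the power of two with $4m\le Q<8m$. Identify $\F_2^m\times\F_{2^m}$ linearly with $\F_2^k\subseteq\F_Q^k$. Let $I_i=\F_2\times\F_Q\times\F_Q^k$ and $\iota(w)=(0,1,w)$. Fix an $\F_2$-linear map $\ell:\F_Q\to\F_2$ with $\ell(1)=1$, and define
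\[
P_t(p)=\sum_{w\in\F_2^k}\varphi_w(t)\prod_{j=1}^k(p_j+w_j+1),\qquad\xi_{(v,\lambda,p)}(t)=v+\ell(\lambda P_t(p)).
\]
Each $\xi_u$ is affine in $t$, and $\xi_{\iota(w)}=\varphi_w$. Write $p^{j,\theta}$ for $p$ with its $j$th coordinate set to $\theta$. The check triples, given by their components in $I_i$, are
\begin{gather}
\bigl((v+v',\lambda+\lambda',p),\ (v,\lambda,p),\ (v',\lambda',p)\bigr),\label{eq:c1}\\
\bigl((v+v',\lambda,p^{j,\mu\theta+(1+\mu)\theta'}),\ (v,\mu\lambda,p^{j,\theta}),\ (v',(1+\mu)\lambda,p^{j,\theta'})\bigr),\label{eq:c2}
\end{gather}
for all values of the parameters, where $\mu,\theta,\theta'\in\F_Q$. Since $P_t$ is affine over $\F_Q$ in each coordinate, (A2) holds.

The triples \eqref{eq:c1} form one affine subspace, and the triples \eqref{eq:c2} form one for each choice of $(j,\mu,\theta,\theta')$. So $\Gamma_i$ is a union of at most $3+kQ^3\le1027m_i^4$ affine subspaces. Also $\Delta_i=b+3+(k+1)\log_2Q\le b+m_i^2$. Since $m_i\le2^{m_{i-1}/5}$ and $m_{i-1}\ge\lfloor b/10\rfloor$, assumption (A1) holds for large $b$.

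\emph{Decoding.} Let stage $i\ge2$ be reached, and fix a bank and a name $S$. The points with a given $c$-address in this stage have density $2^{-b-2}/|I_i|$. The number of input gates that are not intact is therefore at most $5\cdot6\cdot\eta\,2^{b+2}|I_i|<|I_i|/8$.

Call $(\lambda,p)$ \emph{solved} if the input gates $(0,\lambda,p)$ and $(1,\lambda,p)$ of $I_i$ are both complete. By Lemma~\ref{lem:run}, fewer than a quarter of the pairs are unsolved. If the last two pairs of a check triple are solved, then so is the first. Indeed, given $t$, choose $v$ and $v'$ so that the last two functions $\xi$ vanish at $t$. Then $v+v'$ is the unique value for which the first vanishes at $t$, and the second item of Lemma~\ref{lem:run} applies.

Let $U$ be the set of $p$ for which all pairs $(\lambda,p)$ are solved. By \eqref{eq:c1}, $p\in U$ as soon as more than half of these pairs are solved. So $|U|>Q^k/2$. By \eqref{eq:c2}, an axis-parallel line with two points in $U$ lies entirely in $U$. If some point were outside $U$, then varying its coordinates one after another would give at least $(Q-1)^k\ge(1-k/Q)Q^k\ge Q^k/2$ points outside $U$. Hence $U=\F_Q^k$, and all input gates are complete.

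The intended interpretation is thus $(\eta,2^{-m_s})$-hard. Since $m_{i+1}/10\ge2^{m_i/10}$, we have $m_s\ge10\,\tow(2^b)$. Proposition~\ref{prop:reduce} now gives one finite family of complexity $1$ with
\[
q^\pm_\cF(c_02^{-b}/1000)\ge\tow(2^b)\qquad\text{for all large }b.
\]
To finish, take the largest $b$ with $c_02^{-b}/1000\ge\eps$.
\end{proof}

\subsection{Higher complexity}

The number of stages above was limited because each stage needed its own share of the space. We now store the inputs of all stages in a few polynomials of bounded degree. These can be recovered at every point after any small change, so the cells of the stages may be arbitrarily small.

\begin{proof}[Proof of Theorem~\ref{thm:ack}]
Let $d=k+1$ and $D=d+4$. Define trees $\mathcal T(l,n)$ recursively. The tree $\mathcal T(0,n)$ is a single stage with $m=n$. For $l\ge1$, the root of $\mathcal T(l,n)$ has the space $\F_2^n$ and $n$ children, labeled by the unit vectors. Their subtrees are $\mathcal T(l-1,\Ack_{l-1}^{(j)}(n))$ for $j=0,\dots,n-1$. By induction, the stages of $\mathcal T(l,n)$ have $m=n,n+1,\dots,\Ack_l(n)-1$ in this order, and $\dim Y_v\le m_i$ for every proper ancestor $v$ of a stage $i$.

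We use $\mathcal T(d,n)$ with $n$ large. Let $\kappa_i=1$ and $N_i=\binom{m_i}2$, let $\iota$ be the identity map, and use no check triples. Then $\Delta_i\le(d+1)(m_i+2)$ and $m_{i+1}=m_i+1$, so (A1) holds. Put $\eta=2^{-4(d+1)n}$, which is less than $2^{-3\Delta_1}/3$ and less than $2^{-D-2}$.

\emph{The polynomials.} Fix a stage, and write $m=m_i$ and $N=N_i$. There are $N$ exponents $e<2^m-1$ with exactly two binary digits equal to $1$. For each of them, the map $j\mapsto j^e$ on $\F_{2^m}$ is quadratic over $\F_2$. The elements $\alpha^e$ are distinct, so the Vandermonde matrix $(\alpha^{er})$, with $0\le r<N$, is invertible. Hence, for each $r<N$, some combination of these maps equals $1$ at $\alpha^r$ and $0$ at the other $\alpha^{r'}$ with $r'<N$. Composing with an $\F_2$-linear functional that sends $1$ to $1$ gives a polynomial $\delta_r:\F_{2^m}\to\F_2$ of degree at most $2$ with the same values. The functions
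\[
\xi_{(o,j)}(t)=\sum_{o'\in\F_2}\sum_{r<N}(o+o'+1)\,\delta_r(j)\,\varphi_{o',r}(t)
\]
satisfy (A2), and have total degree at most $4$ in $(o,j,t)$.

Fix a bank, a layout name $S$ and an index $c$. Write $\xi^i$ for these functions at stage $i$, and define
\[
w_{S,c}(x)=\sum_{i=1}^s\ \xi^i_{u_i}(\bar x)\prod_{v}\bigl\langle(x_c)_v,\,y_{v,i}\bigr\rangle .
\]
Here $u_i$ is the $I_i$-component of $x_c$, the node $v$ runs over the $d$ proper ancestors of $i$, and $y_{v,i}$ is the label of the child of $v$ on the path to $i$. This polynomial has degree at most $D$. If $x_c\in\cell(i)$, then the $i$th product equals $1$. Every other product vanishes, because its factor at the last common ancestor pairs two distinct unit vectors. So if the $c$-address of $x$ is an input gate, then $x\in G_{S,c}$ exactly when $w_{S,c}(x)=0$.

\emph{One more certificate.} Add names $W^0_{S,c}$ and $W^1_{S,c}$, interpreted as the two level sets of $w_{S,c}$. In (R2), also allow the certificates
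\[
\text{(iii)}\quad\In_c(x)\wedge\bigwedge_{\emptyset\ne J\subseteq[D+1]}W^{\sigma_J}_{S,c}\Bigl(x+\sum_{j\in J}h_j\Bigr),\qquad\text{where }\sum_J\sigma_J=0\text{ in }\F_2,
\]
with new variables $h_j$. The forms in each rule are still distinct, and by Lemma~\ref{lem:cx} they have complexity at most $D$. A polynomial of degree at most $D$ sums to zero over every $(D+1)$-dimensional cube. So (iii) implies $w_{S,c}(x)=0$, and hence $x\in G_{S,c}$. The intended interpretation is therefore still closed, and Lemma~\ref{lem:run} still applies.

Let stage $i$ be reached, and let $x\in G_{S,c}$ have an input gate of stage $i$ as its $c$-address. Choose the $h_j$ at random, and let $\sigma_J$ be the true value of $w_{S,c}$ at the vertex $J$ of the cube. Each vertex with $J\ne\emptyset$ is uniform in $V$, so it is missing from the corresponding set of $(P')$ with probability at most $2\eta$. As $2^{D+2}\eta<1$, the point $x$ has a certificate of type (iii) in $(P')$. Rule (R2) with $y=z=x$ gives $x\in G'_{S,c}$. So all input gates of stage $i$ are complete.

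Proposition~\ref{prop:reduce} now gives one finite family, of complexity at most $D=k+5$, such that $q^\pm_\cF(c_0\eta)\ge\Ack_{k+1}(n)-11$ for all large $n$. Given a small $\eps$, take the largest $n$ with $c_0\eta\ge\eps$. Then
\[
\lceil1/\eps\rceil+11\le2^{2^n}\le\Ack_k^{(2)}(n).
\]
Since $\Ack_k$ is strictly increasing, $\Ack_{k+1}(n)\ge\Ack_k^{(3)}(n)\ge\Ack_k(\lceil1/\eps\rceil)+11$. This completes the proof.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec:end}

We have not proved an upper bound to match Theorem~\ref{thm:ack}. It remains open whether $q_\cF$ is bounded by a primitive recursive function for each fixed finite family $\cF$. A proof along the lines of \cite{TZ} would need a quantitative inverse theorem for all Gowers norms over $\F_2$; see \cite{Mil} for high characteristic. We close with three further questions.

\begin{itemize}
\item What is the least complexity at which the bound $\tow(O(1/\eps))$ fails? We did not try to optimize the constant $5$ in Theorem~\ref{thm:ack}.
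\item Our patterns use both colors in an essential way. Does some finite family in which every $\sigma$ is all ones require more than polynomially many queries?
\item The patterns in the second part of Theorem~\ref{thm:main} are edge-colored graphs. Is there a similar lower bound for induced graph removal, where the upper bound is a tower of polynomial height \cite{CF}? Our proof does not give one, because a modification of a Cayley graph need not be a Cayley graph.
\end{itemize}

\appendix
\section{Proofs omitted from Section~\ref{sec:rules}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:types}]
Put each nonzero element of $T_0$ in a uniformly random class, independently. Fix a rule and a nonzero $z$, and give the variables random values subject to $L_0=z$. The forms are distinct and nonzero. So each $L_j$ with $j\ge1$ is uniform in $T_0$, and each $L_j+L_{j'}$ with $1\le j<j'$ is either uniform or equal to $z$.

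We can therefore choose greedily $\Omega(2^r)$ such assignments for which all the values $L_j$, $j\ge1$, are nonzero and distinct, also across different assignments. Each assignment has $L_j\in C_{P_j}$ for all $j\ge1$ with constant probability, and these events are independent. They all fail with probability $e^{-\Omega(2^r)}$. For large $r$, a union bound over $z$ and the rules gives the required property, and all classes are nonempty with high probability.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Let $n_0=|T_0|\ge2$. Adjoin a new basis vector $\tau_0$ to $T_0$, and put $\Sigma=\tau_0+T_0$. For each $\sigma\in\Sigma$ adjoin a set $E_\sigma$ of further basis vectors, where the sizes $|E_\sigma|$ are distinct positive multiples of $3n_0$. Let $T$ be the resulting space, and put
\[
B=\{e,\ e+\sigma:\ \sigma\in\Sigma,\ e\in E_\sigma\}.
\]
Let $\nu$ be $0$ on $B\cup\{0\}$ and $1$ on the rest of its domain.

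Write $r(\delta)$ for the number of $b\in B$ with $b+\delta\in B$. Then $r(\sigma)=2|E_\sigma|$ for $\sigma\in\Sigma$, and $r(0)=|B|$. For any other $\delta$, the two basis vectors underlying $b$ and $b+\delta$ are distinct and are determined by $\delta$, so $r(\delta)\le4$. Hence
\begin{equation}\label{eq:gap}
|r(\delta)-r(\sigma)|>2n_0\qquad\text{whenever }\sigma\in\Sigma\text{ and }\delta\ne\sigma.
\end{equation}

We first build a gadget for each $\sigma\in\Sigma$. It has terminals $u,v$ and a vertex $w_b$ for each $b\in B$. The edges $uw_b$ have color $0$, the edges $w_bw_{b'}$ have color $1$, and the edge $vw_b$ has color $\nu(b+\sigma)$. Giving $u,v,w_b$ the labels $0,\sigma,b$ satisfies the first item, with $\sigma$ in place of $z$.

Now take a labeling as in the second item. Translate it so that $u$ has label $0$, and let $\delta$ be the label of $v$. Edges of color $0$ have types in $B\cup T_0$, and edges of color $1$ have types outside $B\cup\{0\}$. So the labels of the $w_b$ are distinct, and all but at most $n_0$ of them lie in $B$. The $r(\sigma)$ edges of color $0$ at $v$ show that $r(\delta)\ge r(\sigma)-2n_0$. The other edges at $v$ show that $|B|-r(\delta)\ge|B|-r(\sigma)-n_0$. By \eqref{eq:gap}, $\delta=\sigma$.

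Finally, the $z$-gadget is obtained by joining the gadgets for $\tau_0$ and $\tau_0+z$ in series.
\end{proof}

\end{document}
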